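\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}
\def\bA{{\mathbb A}}\def\bF{{\mathbb F}}\def\bG{{\mathbb G}}
\def\bP{{\mathbb P}}\def\bQ{{\mathbb Q}}\def\bZ{{\mathbb Z}}
\def\cC{{\mathcal C}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cN{{\mathcal N}}\def\cO{{\mathcal O}}\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}\def\cX{{\mathcal X}}\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}\def\fB{{\mathfrak B}}\def\fc{{\mathfrak c}}
\def\Pic{\mathrm{Pic}}\def\Spec{\mathrm{Spec}\,}

\title{Counting sections of del Pezzo fibrations}
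\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a del Pezzo surface of degree $3$, $4$ or $5$ over the function field of a curve over $\bF_q$, where $q$ is odd and large in terms of the genus. We prove Manin's Conjecture with Peyre's constant when $X$ has a birational morphism to $\bP^2$ over the ground field. The surface need not be split, and its bad fibers are arbitrary. For every $X$, minimal cubic surfaces included, we prove a formula of the predicted shape with an undetermined non-negative constant. The main tool is \'etale homological stability in a linear range.
\end{abstract}

\maketitle

\section{Introduction}

Batyrev's heuristic for Manin's Conjecture over a global function field replaces the number of $\bF_q$-points on a component $M$ of the space of sections by $q^{\dim M}$. Lehmann and Tanimoto studied the resulting sum for del Pezzo fibrations over a complex curve. Under hypotheses on the model, they bounded the sum over non-accumulating components of height at most $d$ by $O(q^dd^r)$ for some $r$ (\cite[Theorem 1.13]{LT22}). They obtained the predicted asymptotic when the generic fiber is a blow-up of $\bP^2$ at rational points and every fiber is a canonical del Pezzo surface of degree $\geq2$ (\cite[Theorem 1.15]{LT22}). In this paper we replace their sum by the actual number of sections.

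Let $B$ be a smooth projective geometrically connected curve of genus $g$ over $\bF_q$, with function field $K$. Let $X$ be a smooth del Pezzo surface over $K$ of Picard rank $\rho$, and let $U$ be the complement of the geometric lines. Fix an anticanonical height $h:X(K)\to\bZ$ coming from an integral model, and put
\[
N(d)=\#\{P\in U(K)\mid h(P)=d\}.
\]
Let $\alpha(X)$ be $\rho$ times the volume of the set of nef classes of anticanonical degree $\leq1$, for the lattice $\Pic(X)^\vee$. Peyre's Tamagawa number (\cite{Pey12}, \cite{LT26}) is
\[
\tau(X)=q^{2-2g}\lim_{t\to1/q}(1-qt)^\rho L(t,\Pic\, X_{\overline K})\prod_v\frac{\omega_v(X(K_v))}{L_v(1/q,\Pic\, X_{\overline K})},
\]
where the $\omega_v$ are the local measures attached to $h$. The values of $h$ may lie in a proper subgroup of $\bZ$, so Manin's Conjecture concerns the mean of a periodic leading coefficient.

\subsection{Main results}

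There is a constant $q_0(g)$ for which the next three theorems hold whenever \emph{$q\geq q_0(g)$ is odd and $X$ has degree $3$, $4$ or $5$}.

\begin{theo}\label{theo:main1}
Suppose that $X$ has a birational morphism to $\bP^2_K$. Then
\begin{equation}\label{eq:main}
N(d)=\bigl(c_d+O(1/d)\bigr)\,q^dd^{\rho-1},
\end{equation}
where $c_d$ is periodic in $d$ with mean value $\alpha(X)\tau(X)$. If $\bF_q$ is algebraically closed in the residue field of each blown-up point, then $c_d=\alpha(X)\tau(X)$ for all $d$.
\end{theo}

\begin{exam}
Theorem \ref{theo:main1} applies to every smooth cubic surface defined by the determinant of a $3\times3$ matrix of linear forms over $K$. This includes surfaces of Picard rank $2$ with geometric monodromy group $S_6$.
\end{exam}

The shape of the formula does not depend on rationality.

\begin{theo}\label{theo:main2}
For every $X$, formula \eqref{eq:main} holds with a periodic sequence $c_d\geq0$. In particular $N(d)=O(q^dd^{\rho-1})$.
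\end{theo}

Both results follow from a count in each numerical class. Extend $h$ to a system of heights $\mathbf h:X(K)\to\Pic(X)^\vee$. Write $|\alpha|$ for the anticanonical degree of a class $\alpha$, and $\delta(\alpha)$ for its least intersection number with a geometric line. On $U(K)$ the function $\delta\circ\mathbf h$ has a lower bound $-\delta_0$.

\begin{theo}\label{theo:main3}
There are a periodic function $c$ on $\Pic(X)^\vee$ and a constant $\eta>0$ such that, whenever $\delta(\alpha)\geq-\delta_0$,
\[
\#\{P\in U(K)\mid\mathbf h(P)=\alpha\}=\bigl(c(\alpha)+O(q^{-\eta\delta(\alpha)})\bigr)\,q^{|\alpha|}.
\]
\end{theo}

\begin{rema}
These results fall short of the full conjecture for del Pezzo surfaces. Outside Theorem \ref{theo:main1} we neither identify the constant nor prove that it is non-zero. We do not treat small or even $q$. Nor do we treat degree $\leq2$, although the geometric theorem of \cite{LT22} includes degree $2$.
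\end{rema}

\subsection{Homological stability}

We enlarge the space of sections by allowing certain base points, and show that adding a base point is an isomorphism on cohomology in a linear range (Theorem \ref{theo:sections}). For based rational curves on a fixed surface, consider the lowest non-zero relative cohomology group of this inclusion. Adding a second base point kills the group, because the second point can be moved to the first. A Lefschetz argument, which is a cohomological form of Movable Bend-and-Break, shows that the group cannot be killed in this way. We then pass to an arbitrary fibration by a degeneration which concentrates the genus, the bad fibers and the monodromy at one point of a rational curve.

\subsection{Comparison to previous works}

Over global function fields, Manin's Conjecture is known for toric varieties (\cite{Bou11}), and its all-the-heights form is known for split quintic del Pezzo surfaces (\cite{BFG26}). The closest results in lower degree, all for large $q$, are:
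\begin{itemize}
\item the asymptotic for constant split quartic surfaces over $\bF_q(t)$ after shrinking the nef cone (\cite{DLTT25}), and its analogue for certain quartic fibrations (\cite{Tan26a});
\item lower bounds for constant split surfaces (\cite{Tan25});
\item the upper bound $q^{(1+\epsilon)d}$ when $q^\epsilon$ is large, for constant surfaces (\cite{Gla25}) and for cubic and quartic fibrations in large characteristic (\cite{Tan26b}).
\end{itemize}
Our theorems cover the whole nef cone, every base curve and every Galois action on the lines.

We use several known ideas. Counting by homological stability, and playing the nilpotence of a stabilization operator against a generation statement, go back to \cite{EVW16}. Katz's Betti number bound is applied as in the appendix of Sawin and Shusterman to \cite{DLTT25}. Our based quasi-maps are analogues of Zastava spaces (\cite{FM99}), and our local models follow Drinfeld (\cite{Dri02}). Breaking off conics and cubics through general points is the method of \cite{Tes09} and \cite{LT22}. We quote from \cite{BLRT23} the irreducibility of spaces of rational curves.

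\section{Preliminaries}

Let $k$ be an algebraically closed field of odd characteristic. Cohomology has coefficients in $\Lambda=\bF_2$. The letter $C$ denotes a large constant which may change from line to line. It is absolute until Section \ref{sec:sections}, and depends only on $g$ from there on.

\subsection{Quasi-maps}

Let $S$ be a del Pezzo surface of degree $3$, $4$ or $5$ over $k$, and let $S^\circ$ be the complement of the lines. A \emph{system of lines} is a class $\ell$ defining a birational morphism to $\bP^2$. The lines generate the monoid of effective classes. The nef monoid is generated by the conic classes, the systems of lines and, in degree $3$, by $-K_S$. For $\gamma$ effective and $L$ a line we have
\[
-|\gamma|\leq\gamma\cdot L\leq|\gamma|,\qquad 0\leq\gamma\cdot\ell\leq2|\gamma|.
\]
The Cox ring is generated by the equations $x_L$ of the lines (\cite{BP04}). Let $\cC\supset S$ be the stack quotient of its spectrum by the N\'eron--Severi torus.

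A \emph{quasi-map} is a morphism from a smooth curve to $\cC$ sending the generic point into $S^\circ$. It amounts to a morphism $s$ to $S$, the \emph{handle}, and finitely many \emph{base classes} $\gamma_t\in\Pic(S)$, such that
\begin{equation}\label{eq:ord}
\operatorname{ord}_tx_L=\gamma_t\cdot L+\operatorname{ord}_ts^*L\geq0\quad\text{for all $L$ and $t$.}
\end{equation}
Let $\ell$ contract $E_1,\dots,E_r$ to $p_1,\dots,p_r$, and put $Z_i=x_{E_i}$. The \emph{chart} $\cC_\ell\supset S$ is the open substack where at most one $Z_i$ vanishes. It is the quotient by $\bG_m^{r+1}$ of the variety of tuples $(f,Z_i,y_i)$, with at most one $Z_i$ zero, such that $f\in\bA^3$ has image $Z_iy_i$ in $\bA^3/p_i$. Hence it is smooth. A point at which a quasi-map leaves $\cC_\ell$ is a \emph{collision}.

We will also meet surfaces of degree $\geq6$. These are toric, and for them a ``line'' means a component of a chosen toric boundary. Then $\cC$ is smooth, and we put $\cC_\ell=\cC$. On $\bP^1\times\bP^1$ a ruling takes the place of $\ell$.

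\begin{lemm}\label{lemm:base}
\begin{enumerate}
\item Base classes are effective. If $|\gamma_t|=1$, then $\gamma_t$ is a $(-1)$-curve through $s(t)$.
\item Along a quasi-map to $\cC_\ell$, the tangent sheaf of $\cC_\ell$ modulo torsion contains $s^*T_S(-\sum|\gamma_t|\,t)$.
\item Let $S$ have degree $\leq5$. Consider a limit of pointed quasi-maps sending the marked point $b$ to a fixed $x\in S^\circ$. Then $|\gamma_b|\neq1$. If $|\gamma_b|=2$, some conic fibration takes the same value at $s(b)$ and at $x$.
\end{enumerate}
\end{lemm}

\begin{proof}
Each extremal ray of the nef cone contains a sum of lines missing $s(t)$, so (1) follows from \eqref{eq:ord}. Locally, the Cox coordinates are those of $s$ multiplied by $z^{\gamma_t\cdot L}$, and $\gamma_t\cdot L\geq-|\gamma_t|$. This gives (2).

If $|\gamma_b|\leq2$, then $\gamma_b$ is orthogonal to a conic class. The two Cox polynomials defining that fibration do not both vanish at $b$, so its value passes to the limit. The fiber through $x$ is smooth, so (1) excludes $|\gamma_b|=1$.
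\end{proof}

\subsection{Sheaves on cones}\label{sub:cones}

A constructible complex $\cF$ has \emph{depth $\geq d$} if $\cF[d]\in{}^pD^{\geq0}$. Its local cohomology along a subvariety $T$ then vanishes in degrees $<d-\dim T$. The constant sheaf has depth $\geq d$ on a scheme locally defined by $n$ equations in a smooth variety of dimension $d+n$. Direct image under a quasi-finite map preserves a bound on depth, and restriction to a hypersurface loses at most $1$ (\cite[2.2.5, 4.1.10]{BBD}). We call a closed subset \emph{negligible} when, for this reason, removing it does not affect the degrees under discussion.

We often stratify a base as follows. Let $V'\subset V$ be closed, with both smooth over $T$ via $p$, and let $\cG$ be a complex on $T$. By smooth and generic base change, there is a finite stratification of $T$ such that $H^*(V,V';p^*\cG)$ is built from the groups
\begin{equation}\label{eq:strata}
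H^*(T_\mu,\,i_\mu^!\cG\otimes\mathcal K_\mu).
\end{equation}
Here both factors have lisse cohomology, and $\mathcal K_\mu$ has stalks $R\Gamma(V_t,V'_t)$. If the factors begin in degrees $a$ and $b$, then \eqref{eq:strata} begins in degree $a+b$, where it injects into the generic stalk. This remains true after \'etale localization on $T$.

A \emph{cone} is an affine scheme with a $\bG_m$-action contracting it to a point, the vertex. The cohomology of an equivariant complex on a cone is its stalk at the vertex (\cite[Lemma 6]{Bra03}). Let $\cF,\cF'$ be equivariant complexes on cones $Y,Y'$, and let $Y'_{(v)}$ be the strict henselization at the vertex. Given $\sigma:Y'_{(v)}\to Y$ and $\sigma^*\cF\to\cF'$, define
\[
\cN(\cF)=\operatorname{fiber}\bigl(R\Gamma(Y,\cF)\to R\Gamma(Y'_{(v)},\cF')=R\Gamma(Y',\cF')\bigr).
\]
The contraction property has three consequences.
\begin{enumerate}
\item[(N1)] $\cN$ is unchanged by restriction to non-empty closed subcones $W,W'$ with $\sigma(W'_{(v)})\subset W$.
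\item[(N2)] Given conical stratifications which correspond under $\sigma$, the complex $\cN$ is built from the complexes $\cN_T$ attached to $Ri_{T*}i_T^!\cF$.
\item[(N3)] Suppose that $T,T'$ map equivariantly to a cone $\Pi$ with vertex $o$, that $T'_{(v)}$ maps to $\Pi_{(o)}$, and that $\sigma$ and the map of sheaves extend over $\Pi_{(o)}$. Then $\cN_T$ can be computed on $T\times_\Pi\Pi_{(o)}$ and $T'\times_\Pi\Pi_{(o)}$.
\end{enumerate}

\section{Breaking rational curves}

Fix $\ell$ and $x_\infty\in S^\circ$, and let $z$ be the coordinate on $\bP^1$. Let $Y_\alpha$ be the space of quasi-maps $\bP^1\to\cC$ of class $\alpha=[s]+\sum\gamma_t$ which send $\infty$ to $x_\infty$. We normalize each $x_L$ to be a monic polynomial of degree $\alpha\cdot L$. Scaling $z$ makes $Y_\alpha$ a cone. Let $M_\alpha\subset Q_\alpha\subset Y_\alpha$ be the open sets of maps to $S$ and to $\cC_\ell$.

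In degree $\leq5$, for $\alpha=a\ell-\sum m_iE_i$, a point of $Q_\alpha$ is a vector $f=x_\infty z^a+\cdots\in k[z]^3$ together with pairwise coprime monic polynomials $Z_i$ of degree $m_i$, where $Z_i$ divides $f\wedge p_i$. The expected dimension is $|\alpha|$. For nef $\beta$ we write $(z-u)^\beta y$ for the result of adding the base class $\beta$ to $y$ at $u$.

\subsection{Free curves}

Let $\mu(s)$ be the least degree of a summand of $s^*T_S$.

On a cubic surface, the conics residual to a line cut out a separable pencil of degree $2$ on it. Thus some tangent plane section has a node at the point of tangency, and so the general one does too. It follows that on any $S$ a rational curve of degree $3$ through two general points is immersed and has $\mu=1$.

\begin{prop}\label{prop:free}
Let $W\subset M_\alpha$ be irreducible, and put $\kappa=|\alpha|-\dim W$. Then $\kappa\geq0$, and a general $s\in W$ satisfies $\mu(s)\geq\delta(\alpha)/6-7\kappa-5$.
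\end{prop}

\begin{proof}
If $S$ is toric, then $Y_\alpha$ is an affine space and $T_S$ is a quotient of $\bigoplus\cO(L)$. So assume that $S$ has degree $\leq5$. We may take $W$ closed and stable under affine changes of $z$.

Suppose first that $W$ dominates $S$. Let $x_0$ be the generic point of $S$, and choose a line $L$ with $\alpha\cdot L>0$. The closure of $\{s\in W\mid s(0)=x_0\}$ is a cone, so its hypersurface $x_L(0)=0$ is non-empty of dimension $\dim W-3$. Take a generic point of this hypersurface, with handle $s'$ and total base class $\gamma$. Let $W'$ be the closure over $k$ of the affine orbit of $s'$, and let $\kappa'$ be the corresponding number.

By Lemma \ref{lemm:base}, $|\gamma_0|\geq2$, and in case of equality $s'$ and $x_0$ are algebraically dependent. The positions of the base points of degree $1$ are algebraic over $s'$. Counting transcendence degrees gives
\[
\kappa-\kappa'\geq\max(|\gamma_0|-3,0)+\tfrac12(|\gamma|-|\gamma_0|).
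\]
Thus either $\kappa'<\kappa$ and $|\gamma|\leq5(\kappa-\kappa')$, or $\kappa'=\kappa$ and $\gamma=\gamma_0$ has degree $2$ or $3$. Call the step \emph{good} if $\kappa'=\kappa$ and $W'$ dominates $S$. In a good step $s'$ is generic in $W'$. The stable limit is then $s'$ together with either a general conic or a cubic through the two independent general points $s'(0)$ and $x_0$.

The bundle $T_S(-K_S)=\Omega_S(-2K_S)$ is globally generated. Twist $T_S$ on the stable limit by a line bundle of degree $-\mu(s')-1$ on the handle and of the anticanonical degree on every other component. Then $H^1$ vanishes, so $\mu(W)\geq\mu(W')-|\gamma|$. In a good step we may instead twist by degree $0$ on a conic and by degree $-1$ on a cubic. This gives $\mu(W)\geq\mu(W')$ and $\mu(W)\geq\mu(W')+1$ respectively.

We iterate, and after a good conic step we choose $L$ in a fiber of that conic fibration. Two consecutive conics then have intersection number $1$ or $2$, so they are transverse at a general point. On their union, $T_S$ twisted down at the two end points has no $H^1$. Hence any two consecutive good steps raise $\mu$ by at least $1$.

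The process ends with a family $W''$ which is constant or consists of degree $e$ covers of one curve $R$ through $x_\infty$. Here $\dim W''\leq2e$ and $|R|\geq2$, so $\kappa\geq\kappa''\geq0$. If $|R|=2$, then $\delta=\mu=0$ on $W''$. Otherwise $e|R|\leq3\kappa''$, and this bounds both $\delta$ and $-\mu$ on $W''$.

At most $\kappa+1$ steps are not good, and they remove a total degree of at most $5(\kappa-\kappa'')+3$. There are therefore at least $(\delta(\alpha)-5\kappa-3)/3$ good steps. Pairing them gives
\[
\mu(W)\geq-5\kappa-3+\frac12\Bigl(\frac{\delta(\alpha)-5\kappa-3}{3}-\kappa-2\Bigr),
\]
which implies the claim.
\end{proof}

\begin{coro}\label{coro:bad}
We have $\dim Y_\alpha\leq|\alpha|$ and $\dim(Y_\alpha\setminus M_\alpha)<|\alpha|$. Let $m\geq1$ and $\delta(\alpha)\geq Cm$. Outside a closed subcone of dimension $<|\alpha|-m$, the total base degree is at most $2m$, the handle has $\mu\geq\delta(\alpha)/7$, and $\prod x_L$ has total multiplicity at most $Cm$ on any set of $3m$ points.
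\end{coro}

\begin{proof}
By Lemma \ref{lemm:base}(1), the quasi-maps with total base class $\gamma$ and handle in a family of codimension $\kappa$ form a set of dimension at most $|\alpha|-\kappa-|\gamma|/2$. With Proposition \ref{prop:free} this gives every claim but the last.

If $\mu(s)\geq4m+1$, then evaluation on any divisor of length $4m+1$ is smooth at $s$. Mapping such a divisor into a line is a condition of codimension $4m+1$, while the divisors supported on $3m$ points depend on $3m$ parameters. Now apply \eqref{eq:ord}.
\end{proof}

\subsection{Local models}

Until Corollary \ref{coro:jets} we assume that $S$ has degree $\leq5$. Factor $Z_i=Z_i^\flat Z_i^\sharp$, where the $Z_i^\sharp$ are pairwise coprime and prime to a monic multiple $D$ of $\prod Z_i^\flat$. Such factorizations are \'etale over the space of the $Z_i$.

Let $\cV$ be the space of tuples $(f,Z^\flat,Z^\sharp,D)$ with $Z_i^\sharp\mid f\wedge p_i$. The \emph{local model} $\cZ$ is the stack of triples $(Z^\flat,D,\varphi)$, where $\varphi\in(k[z]/D)^3$ is taken up to units. Its stabilizers are connected. Reduction of $f$ gives a map $p:\cV\to\cZ$. Whether a point of $\cV$ lies in $Q_\alpha$, or in $Y_\alpha$, depends only on its image in $\cZ$.

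\begin{lemm}\label{lemm:smooth}
The map $p$ is smooth at any point of $Y_\alpha$ with $\mu(s)\geq\deg D+\sum|\gamma_t|$.
\end{lemm}

\begin{proof}
A deformation in $\cZ$ lifts locally on $\bP^1$, since $f$ is unconstrained near $D$ and $\cC_\ell$ is smooth. The local lifts form a torsor under a coherent sheaf of rank $2$. Modulo torsion this sheaf contains $s^*T_S(-D-\sum|\gamma_t|\,t-\infty)$, by Lemma \ref{lemm:base}(2). Its $H^1$ therefore vanishes.
\end{proof}

Let $\beta=a\ell-\sum m_iE_i$ be nef. Consider the affine space of pairs $(Z,\varphi)$ with $Z_i$ monic of degree $m_i$ and $\varphi=\sum\varphi_nz^n$ reduced modulo $z^{a+1}\prod Z_i$. Let $\cZ_\beta^\circ$ be the smooth subvariety where the $Z_i$ are pairwise coprime and $Z_i\mid\varphi\wedge p_i$.

\begin{lemm}\label{lemm:branch}
For general $x\in S^\circ$, the closure of $\cZ_\beta^\circ$ has exactly one branch at each point with $Z_i=z^{m_i}$ and $\varphi=z^a(x+O(z))$.
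\end{lemm}

\begin{proof}
We first show that the space $M_\beta$ based at $x$ is irreducible and generically parametrizes free curves. By \cite[Theorem 1.5]{BLRT23}, in odd characteristic and degree $\geq3$ the maps $\bP^1\to S$ in a given nef class form an irreducible family. So for generic $x$ the geometric components of $M_\beta$ are Galois conjugate.

Write $\beta$ as a sum of generators of the nef monoid, and attach a general curve through $x$ in each of these classes to a contracted component. The resulting stable maps are unobstructed and smooth to free curves. If they form a geometrically irreducible family, then they single out one component, which must be the only one.

Irreducibility is clear for conics and for systems of lines. For $-K_S$ on a cubic, the family is birational to the section of $S$ by the polar quadric of $x$. The total incidence variety is irreducible, so the components of this section are conjugate and have equal classes. If there were more than one, the quadric would be a pair of planes. But it is smooth at $x$ and its tangent plane section has rank $2$, so it has rank $4$.

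Now slice the closure of $\cZ_\beta^\circ$ by fixing $\varphi_n$ for all $n\geq a$. Every branch meets the slice in dimension $\geq|\beta|$. Scaling $z$ degenerates the slice to its weighted tangent cone, which lies in $Y_\beta$. By Corollary \ref{coro:bad}, the tangent cone of each analytic component of the slice contains $M_\beta$.

At a free point of $M_\beta$, the variety $\cZ_\beta^\circ$ is smooth over the space of $(\varphi_n)_{n\geq a}$, so the degeneration is smooth there. Thus the slice has exactly one analytic component, and that component meets $\cZ_\beta^\circ$. Distinct branches are disjoint over $\cZ_\beta^\circ$, which finishes the proof.
\end{proof}

\section{Stability for rational curves}

\begin{defi}
A \emph{constraint} over an algebraically closed extension of $k$ is a triple $j=(\Sigma,D,\xi)$, where $\Sigma\subset\bA^1$ is finite, $D$ is an effective divisor supported in $\Sigma$, and $\xi:D\to\bP^2$ is a morphism. Let $Q_\alpha(j)\subset Q_\alpha$ be the locus where no $Z_i$ vanishes on $\Sigma$ and $f|_D$ generates $\xi$.
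\end{defi}

Put $e_i=\deg\xi^{-1}(p_i)$, $e=\sum e_i$ and $\bar\alpha=\alpha-\sum e_iE_i$. The class $\bar\alpha$ is the expected class of a general handle. We define the length and the codimension of $j$ by
\[
\nu(j)=\#\Sigma+\deg D-e,\qquad
\kappa(j)=\#\Sigma+2\deg D-e-\operatorname{trdeg}_kk(j).
\]
Counting parameters gives $\kappa(j)\geq e$.

For $b\notin\Sigma$, multiplying $f$ by $z-b$ is a closed immersion $\sigma_b:Q_{\alpha-\ell}(j)\to Q_\alpha(j)$. Its effect on cohomology does not depend on $b$. After rescaling we may take $b=1$, and we set
\[
\cN^n(\alpha,j)=H^n\bigl(Q_\alpha(j),\,\sigma_1Q_{\alpha-\ell}(j)\bigr).
\]

\begin{theo}\label{theo:curves}
There are absolute constants $C_0,C_1,C_2$ such that $\cN^n(\alpha,j)=0$ for all $n\leq i$ whenever
\[
\Phi(\alpha,j):=\delta(\bar\alpha)-C_0\nu(j)-C_1\kappa(j)\geq C_2(i+1).
\]
\end{theo}

We choose $C_0$, $C_1$ and $C_2$ large, in that order. The proof is by induction on $i$ and, for fixed $i$, on $\kappa(j)$. In the next three lemmas we assume both induction hypotheses, but only that $\Phi(\alpha,j)\geq C_2(i+1)-200$. Since $\deg D\leq\nu+\kappa$, Corollary \ref{coro:bad} and Lemma \ref{lemm:smooth} show that all maps to local models used below are smooth outside a negligible set.

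\subsection{Boundary strata}

Let $A$ be a smooth variety with an equivariant quasi-finite map to the space of constraints with ordered support $t=(t_1,\dots,t_n)$. Assume that the orders of contact with the $p_i$ are constant on $A$, and let $j$ be the generic member. The total space $\cQ$ of the $Q_\alpha(a)$ has expected dimension
\[
d=|\bar\alpha|+\#\Sigma-\kappa(j),
\]
and has a quasi-finite map $\iota$ to the cone $Y_\alpha\times\bA^n$.

At a point of this cone, call the $t_a$ and the collisions \emph{special}. Let $Z^\flat$ be the part of $Z$ supported at the special points. We use the local model with modulus $D\prod Z_i^\flat$, keeping $t$ as a parameter. Then $\cQ$ is pulled back from a quasi-finite map $\cZ^\circ\to\cZ$ with $\cZ^\circ$ smooth over $A$. Outside a negligible set, $R\iota_*\Lambda$ is therefore pulled back from $\cZ$. The same complex on $\cZ$ serves for $\alpha-\ell$.

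Stratify the closure of $\iota(\cQ)$ first by the combinatorial type of $Z^\flat$, and then by conical strata of $\cZ$. At the generic point of a stratum of $\cZ$, put $G=\gcd(\varphi,D\prod Z_i^\flat)$. Dividing $f$ by $G$ identifies the corresponding fiber with $Q_{\alpha'}(j')$, where
\[
j'=\Bigl(\text{special points},\ \tfrac1GD\textstyle\prod Z_i^\flat,\ \tfrac1G\varphi\Bigr),\qquad
\alpha'=\alpha-(\deg G)\ell+\textstyle\sum(\deg Z_i^\flat)E_i.
\]
Sheaves pulled back from $\cZ$ are constant on this fiber, since stabilizers are connected. By (N3) we may assume that the special points lie near $0$, and so away from $1$. Then $\cN_T$ has the form \eqref{eq:strata}, with fiber cohomology $\cN^*(\alpha',j')$.

\begin{lemm}\label{lemm:numerics}
Consider a stratum of dimension $d-m$ with $m\leq i+1$. Put $\gamma=\bar\alpha-\bar\alpha'$ and $\Delta=\#\Sigma'-\#\Sigma$. Then $\gamma$ is effective, $\Delta\leq m$, and
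\[
\kappa(j')=\kappa(j)+m-|\gamma|+\Delta,\qquad\nu(j')\leq\nu(j)+\Delta+3|\gamma|.
\]
In particular $\Phi(\alpha',j')\geq\Phi(\alpha,j)-3C_1m$.
\end{lemm}

\begin{proof}
Adding $\xi^{-1}(p_i)$ to $Z_i$ maps $\cQ$, and hence its closure, into $Y_{\bar\alpha}$. By Lemma \ref{lemm:smooth}, applied to longer jets, a general point of the fiber has exactly the orders of contact prescribed by $j'$. Its base classes at the special points, taken in $Y_{\bar\alpha}$, therefore add up to $\gamma$.

\'Etale locally, the pair $(\cZ,\cZ^\circ)$ is a product of one factor for the $t_a$ and one factor for each further collision. Each further collision is a boundary point of its factor and costs one dimension. Hence $\Delta\leq m$.

The formula for $\kappa$ is the identity $d-m=|\bar\alpha'|+\#\Sigma'-\kappa(j')$. Finally,
\[
\nu(j')-\nu(j)=\Delta+\textstyle\sum\gamma\cdot E_i-\gamma\cdot\ell=\Delta+2\gamma\cdot\ell-|\gamma|.\qedhere
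\]
\end{proof}

\subsection{Adding base points}

\begin{lemm}\label{lemm:operators}
For nef classes $\beta$ with $|\beta|\leq200$ there are canonical maps
\[
\sigma_\beta^*:\cN^i(\alpha,j)\to\cN^i(\alpha-\beta,j).
\]
They satisfy $\sigma_{\beta+\beta'}^*=\sigma_{\beta'}^*\sigma_\beta^*$ and $\sigma_\ell^*=0$.
\end{lemm}

\begin{proof}
We work over the field of $j$, and write $\cN^i(-)$ for cohomology relative to the image of $\sigma_1$. Put $\bA^\circ=\bA^1\setminus(\Sigma\cup\{1\})$. For a dense open set $S_0\subset S^\circ$, let $\cU_\alpha\subset Q_\alpha(j)\times\bA^\circ$ be the set of pairs $(y,u)$ with $y(u)\in S_0$.

Stratify the complement of $\cU_\alpha$ by the local model at $u$. The fibers of a stratum of codimension $m$ differ from $(\alpha,j)$ by at most $Cm$ in class, length and codimension. By induction their relative cohomology begins in degree $\geq i-m+1$. By purity the stratum contributes only in degrees $\geq i+m+1$. Thus
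\begin{equation}\label{eq:purity}
\cN^i(\alpha,j)=\cN^i(Q_\alpha(j)\times\bA^\circ)=\cN^i(\cU_\alpha).
\end{equation}
For the same reason, this group injects into that of the fiber over a generic jet of bounded length at a generic point $u$.

Consider the points of $Y_\alpha$ which satisfy $j$, have no collision at $1$, and have $Z$ of total multiplicity $\leq C$ at the collisions. Let $\widetilde Y_\alpha$ be the normalization of the closure of $Q_\alpha(j)$ in this set, with a negligible set removed. The direct image of $\Lambda$ from $\widetilde Y_\alpha$ is $\iota_*\Lambda$. The complex $\tau_{\geq1}R\iota_*\Lambda$ comes from local models whose fibers have no relative cohomology below degree $i$. By \eqref{eq:strata}, every $\omega\in\cN^i(\alpha,j)$ extends uniquely to a class $\widetilde\omega$ on $\widetilde Y_\alpha$.

By Lemma \ref{lemm:branch}, for small $S_0$ the map $(y,u)\mapsto(z-u)^\beta y$ sends $\cU_{\alpha-\beta}$ into the unibranch locus. It therefore lifts uniquely to $\widetilde Y_\alpha$, up to a purely inseparable cover. We define $\sigma_\beta^*\omega$ by pulling back $\widetilde\omega$ and using \eqref{eq:purity}.

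By normality, the lift extends to the open part of $\widetilde Y_{\alpha-\beta}\times\bA^\circ$ where the multiplicities stay bounded. The same uniqueness of extension, with $u$ counted as a special point, shows that there $\widetilde\omega$ pulls back to the extension of $\sigma_\beta^*\omega$. Pulling back further along $(y,u)\mapsto((z-u)^{\beta'}y,u)$ gives the composition law.

For $\beta=\ell$, the map is defined on all of $Q_{\alpha-\ell}(j)\times(\bA^1\setminus\Sigma)$. The pullback of $\omega$ is independent of $u$. It vanishes at $u=1$, where the map lands in the image of $\sigma_1$.
\end{proof}

\subsection{Movable Bend-and-Break in cohomology}

\begin{lemm}\label{lemm:lefschetz}
Let $L$ be a line and let $0\neq\omega\in\cN^i(\alpha,j)$. Then $\sigma_\beta^*\omega\neq0$ for some nef $\beta$ with $|\beta|\leq3$ and $\beta\cdot L>0$.
\end{lemm}

\begin{proof}
Rescaling by a transcendental does not increase $\kappa$. So we may assume that $j$ is the generic member of a family $A$ as above. After shrinking $A$ and passing to an equivariant finite \'etale cover, the cohomology groups of $Q_\alpha(a)$ and $Q_{\alpha-\ell}(a)$ are constant. The monodromy on $\cN^i(\alpha,j)$ is then unipotent. It preserves the common kernel of the maps $\sigma_\beta^*$ in the statement, so it is enough to treat an invariant $\omega$.

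Let $x$ be the generic point of $S$, and let $k_1$ be an algebraic closure of $k(x)$. Over $k_1$, enlarge the family by a variable point $b$ at which the value is required to be $x$. This raises $\nu$ by $2$. It also raises $\kappa$ by $2$, when the latter is computed over $k_1$. Let $\cF=R\iota_*\Lambda$ for the enlarged family. By \eqref{eq:purity} and the sentence after it, $\omega$ defines a non-zero class in $\cN^i(\cF)$.

By (N1), this class stays non-zero on the hypersurface $W=\{x_L(b)=0\}$. The complex $\cF|_W$ has depth $\geq d-1$, so along a stratum of dimension $d-m$ its costalks begin in degree $m-1$. If $m\geq2$, then Lemma \ref{lemm:numerics} and the induction on $i$ show that the fiber has no relative cohomology in degrees $\leq i-m+1$. Thus only strata with $m=1$ can contribute. By the product structure of the local model, these have no collision away from $\Sigma\cup\{b\}$.

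On such a stratum $f(b)=0$, so $|\gamma_b|\geq2$ by Lemma \ref{lemm:base}(3). If $|\gamma_b|=2$, the same lemma shows that $j'$ and $x$ are algebraically dependent over $k$. Computing over $k$, we obtain
\begin{equation}\label{eq:gain}
\kappa(j')\leq\kappa(j)+3-|\gamma|+\Delta-\epsilon,
\end{equation}
where $\epsilon=1$ if $|\gamma_b|=2$ and $\epsilon=0$ otherwise.

\textbf{Case 1:} $b$ coincides with a point of $\Sigma$. Then $\Delta\leq-1$, so $\kappa(j')\leq\kappa(j)-|\gamma|/3$. Also $\nu(j')\leq\nu(j)+2+3|\gamma|$. Hence $\Phi(\alpha',j')\geq\Phi(\alpha,j)+C_1/2$. By the induction on $\kappa$, the stratum contributes nothing.

\textbf{Case 2:} $b\notin\Sigma$. The local model is the product of a factor at $\Sigma$ and a factor at $b$, and the stratum lies in the boundary of the second factor. Since $m=1$, it is generic in the first. Thus $j'$ consists of $j$ and a jet at $b$, and $\kappa(j')\geq\kappa(j)$. By \eqref{eq:gain} we have $|\gamma|\leq3$, and both $b$ and the jet are generic over $k(j)$. By \eqref{eq:ord}, $\gamma$ is nef and $\gamma\cdot L>0$.

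Our class must be non-zero on the generic fiber of a stratum from Case 2, with coefficients in the stalk of $\iota_*\Lambda$. That stalk consists of the functions on the branches of the enlarged family. Each of these branches maps to the unique branch given by Lemma \ref{lemm:branch}. On each of them the class is therefore the restriction of $\sigma_\gamma^*\omega$, which must be non-zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:curves}]
Suppose that $0\neq\omega\in\cN^i(\alpha,j)$. Apply Lemma \ref{lemm:lefschetz} twice for each line in turn. We obtain a nef class $\beta$ with $|\beta|\leq162$ and $\sigma_\beta^*\omega\neq0$, such that $\beta\cdot L\geq2$ for all $L$. Then $\beta-\ell$ is nef, so $\sigma_\beta^*\omega=\sigma_{\beta-\ell}^*\sigma_\ell^*\omega=0$. This is a contradiction.
\end{proof}

\begin{coro}\label{coro:jets}
Let $S$ have degree $\geq3$. Let $\xi:D\to S$ be a morphism from a divisor in $\bA^1$ which maps no connected component of $D$ into a line. Let $Q_\alpha(\xi)\subset Q_\alpha$ be the locus of quasi-maps restricting to $\xi$. If $b\notin D$ and $\delta(\alpha)\geq C(\deg D+i+1)$, then
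\[
H^n\bigl(Q_\alpha(\xi),\,(z-b)^\ell Q_{\alpha-\ell}(\xi)\bigr)=0\quad\text{for }n\leq i.
\]
\end{coro}

\begin{proof}
In degree $\leq5$, remove the fixed divisor $\xi^*E_i$ from $Z_i$. The pair then maps to a space of jets in $\bP^2$ of length $2\deg D$, smoothly outside a negligible set. Theorem \ref{theo:curves} applies to the fibers. In the toric case, both spaces are affine bundles over the space of lifts of $\xi$ to Cox coordinates.
\end{proof}

\section{Stability for sections}\label{sec:sections}

In this section $k=\overline\bF_q$ and $X$ is a del Pezzo surface of degree $\geq3$ over $k(B)$. In degree $\geq6$ we fix a toric boundary defined over $k(B)$. Terms $O(1)$ may depend on $X$ and on the model chosen next.

By smoothening (\cite[3.1, Theorem 3]{BLR90}), $X$ has a projective model whose smooth locus $\cX$ contains every section. Over a dense open set $B^\circ$ it is a smooth family of del Pezzo surfaces. Let $\cS\to B$ be the smooth stack obtained by enlarging $\cX|_{B^\circ}$ to the union of all the charts $\cC_\ell$ in the relative Cox stack. A \emph{quasi-section} is a section of $\cS$ with generic point in $U$.

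Fix a linear extension of divisor classes from $X$ to $\cX$. A quasi-section then has a height $\alpha\in\Pic(X)_\bQ$, in which base classes are included. The lines are parametrized by a finite cover $\Gamma\to B$, and the $x_L$ cut out a divisor $Z$ on $\Gamma$. Over the bad points we define $Z$ using the closure of the universal line in $\cX\times_B\Gamma$.

\begin{defi}
A \emph{local condition} $\fc$ consists of a section $\xi$ of $\cX$ over a divisor $D$ containing $B\setminus B^\circ$, and of finitely many pairs $(b,\ell)$ at distinct points $b\notin D$. Its size $n$ is $\deg D$ plus the number of pairs. Let $M_\alpha(\fc)$ be the space of quasi-sections of height $\alpha$ which restrict to $\xi$ and send each $b$ into $\cC_\ell$.
\end{defi}

Spaces of sections of such stacks over a projective curve are algebraic (\cite[Theorem 1.2]{HR19}). Since $\cS$ is smooth, $M_\alpha(\fc)$ is locally defined by the expected number of equations. Its expected dimension is $|\alpha|-2\deg D+O(1)$. For each pair $(b,\ell)$, adding the base class $\ell$ at $b$ is a closed immersion
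\[
\sigma_b:M_{\alpha-\ell}(\fc)\to M_\alpha(\fc).
\]
Here, in a height, $\ell$ stands for the average of its conjugates.

\begin{theo}\label{theo:sections}
\begin{enumerate}
\item We have $\dim M_\alpha(\fc)\leq|\alpha|+O(1)$.
\item Suppose that $\delta(\alpha)\geq C(n+i)+O(1)$. Then $M_\alpha(\fc)$ is smooth of the expected dimension outside a subset of codimension $>i+1$. Its cohomology relative to the image of any $\sigma_b$ vanishes in degrees $\leq i$.
\item The sum of the compactly supported $\bQ_2$-Betti numbers of $M_\alpha(\fc)$ is at most $C^{|\alpha|+n+O(1)}$.
\end{enumerate}
\end{theo}

\subsection{Degenerating the base}

Choose a point $\infty\in B^\circ$ which does not occur in $\fc$. Let $S$ be the fiber over it, and choose $x_\infty\in S^\circ$ and a class $\ell$ on $S$. Let $M\subset M_\alpha(\fc)$ and $M'\subset M_{\alpha-\ell}(\fc)$ be the loci with value $x_\infty$ at $\infty$. The estimates below are uniform in these choices, because by Riemann--Roch denominators can be cleared with poles of bounded order at $\infty$.

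Let $1/z$ be a parameter at $\infty$. Filter $R=\cO(B\setminus\infty)$ by pole order, and put
\[
\mathcal R=\bigoplus_aR_{\leq a}\,\varepsilon^a,\qquad\fB=\Spec\mathcal R\to\bA^1_\varepsilon.
\]
The fibers over $\varepsilon\neq0$ are copies of $B\setminus\infty$. The special fiber is the $z$-line with a cusp at $0$, and its ring contains $z^{2g}k[z]$. Away from the cusp, $\fB$ maps to $B$ and contracts the special fiber to $\infty$.

The same construction for $\Gamma$ gives a family $\mathfrak G$. Its special fiber has one sheet for each point $\infty_L$ over $\infty$, that is, for each line of $S$. Choose a homogeneous $\zeta\in\mathcal R$ restricting to $z^{2g+1}$. For an effective cycle $Z$ in a fiber of $\fB$ or $\mathfrak G$, put $\chi_Z=\prod_{t\in Z}(\zeta-\zeta(t))$.

We give $M\times\bG_m$ the following coordinates, in addition to $\varepsilon$.
\begin{itemize}
\item The cycle $Z$ on $\mathfrak G$.
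\item The vector $\chi_{Z+D_0}^cu$. Here $u$ is the list of affine coordinates of a fixed embedding of $U$, and $D_0$ is a divisor of degree $n+O(1)$ containing $\fc$ and all fixed denominators. For an absolute constant $c$ this vector has entries in $\mathcal R$. Its leading coefficient is $u(x_\infty)$.
\item For $\infty_L\neq\infty_{L'}$ on the same component of $\Gamma$, the number
\[
\lambda_{LL'}=\varepsilon^{e(3+\ell\cdot L-\ell\cdot L')}\prod_{t\in Z}\psi_{LL'}(t),
\qquad\operatorname{div}\psi_{LL'}=e(\infty_{L'}-\infty_L).
\]
Such functions exist for some $e>0$, since every $k$-point of a Jacobian is torsion.
\end{itemize}
All weights are positive, so the closure $\cY$ of the image is a cone. Define $\cY'$ from $M'$ in the same way, with the exponent $3e$ in $\lambda$. Near the vertex of $\cY'$, adding the base class $\ell$ along a local section of $\fB$ through $z=1$ defines a map $\sigma$ to $\cY$.

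Divisibility of functions is a closed condition. Hence $Z$ and the units of $U$ define on $\cY$ a family of maps to the Cox stack, away from the cusp and the bad points.

The injection $\iota:M\times\bG_m\to\cY$ is a universal homeomorphism onto an open subset. To check this on a valuation ring, suppose that both of its points lie in the image. They have the same degree against an ample class of the projective model. So no degree is lost at a bad point, and the family extends there.

\begin{lemm}\label{lemm:special}
There is a class $\widetilde\alpha\in\Pic(S)$ within $O(1)$ of $\alpha$ such that the fiber $\cY_0$ over $\varepsilon=0$ injects into $Y_{\widetilde\alpha}\times\bA^{O(1)}$.
\end{lemm}

\begin{proof}
Realize a point of $\cY_0$ over a valuation ring with $v(\varepsilon)=1$. Let $w_L$ be the sum of $v(1/z(t))$ over the points $t\in Z$ reducing to $\infty_L$. Each summand is at most $1$, with equality exactly when $t$ specializes to a non-zero point of the sheet $L$.

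Since the $\lambda_{LL'}$ are integral, $|w_L-w_{L'}|\leq5$ on each component of $\Gamma$. The sum of the $w_L$ on that component is at most the degree of $Z$ there. Hence $w_L\leq\alpha\cdot L+O(1)$.

Choose $\widetilde\alpha$ with $\widetilde\alpha\cdot L$ above these bounds. The limit is a quasi-map on $\bP^1\setminus0$ whose coordinate $x_L$ has at most $\widetilde\alpha\cdot L$ zeros. It therefore extends uniquely to a point of $Y_{\widetilde\alpha}$. This point and the $\lambda_{LL'}$ determine all the coordinates.
\end{proof}

Fix a pair $(b,\ell_b)$ of $\fc$. Let $\cF$ be the direct image under $\iota$ of the sheaf which is $0$ on the image of $\sigma_b$ and $\Lambda$ elsewhere. Define $\cF'$ similarly.

\begin{prop}\label{prop:degenerate}
If $\delta(\alpha)\geq C(n+i)+O(1)$, then $\cN(\cF)$ vanishes in degrees $\leq i$. Moreover, with or without a pair in $\fc$, the space $M$ is smooth of the expected dimension outside a subset of codimension $>i+1$.
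\end{prop}

\begin{proof}
By (N1) we may restrict to $\cY_0$, where $\cF$ has depth $\geq|\alpha|-2n-O(1)$. Apply Lemma \ref{lemm:special} and Corollary \ref{coro:bad} with $m=C(n+i)+O(1)$. The exceptional set of that corollary is negligible, and we discard it.

Call a point of the $z$-line special if $\zeta$ takes the same value there as at $0$ or at a collision. \'Etale locally on $\cY$, write $Z=Z^\flat+Z^\sharp$, where $Z^\flat$ specializes to the special points. Then $\deg Z^\flat\leq Cm$. The contribution of $Z^\sharp$ to $\lambda$ is a power of $\varepsilon$ times a unit. Dividing by this unit gives equivalent coordinates $\lambda^\flat$, which involve only $\varepsilon$ and $Z^\flat$.

\textbf{Step 1: a local model.} Three general linear combinations $u_1,u_2,u_3$ of the coordinates map $U$, and also $S^\circ$, finitely and birationally onto a hypersurface. Let $J$ be the derivative of its equation with respect to $u_3$. Every regular function on $U$ is a polynomial in the $u_a$ divided by $J$. As the projection varies, the functions $J$ generate the unit ideal. We may therefore assume that $J(u)$ has total order at most $Cm$ at the special points. We enlarge $D_0$ by $O(1)$ to contain the denominators of the projection.

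Let $Z^J$ be the cycle of the nearby zeros of $J(u)$, after its poles have been cleared by a power of $\chi_{Z^\flat+D_0}$. Put
\[
\chi=\chi_{Z^\flat+Z^J+D_0}^{\,c},\qquad w=\chi\cdot(u_1,u_2,u_3).
\]
Near $\{\chi=0\}$ the vector $w$ is regular and satisfies a polynomial equation $\Psi(w)=0$. The derivative $I=\partial\Psi/\partial w_3$ divides $\chi^a$ there, for an absolute constant $a$.

Fix a large absolute constant $N\geq3a$. Let $\cZ$ parametrize the tuples $(\varepsilon,Z^\flat,\lambda^\flat,\chi,w^0,\theta)$, where $w^0\in(\mathcal R/\chi^N)^3$ and $\theta\in\mathcal R/\chi^N$ satisfy
\[
\Psi(w^0)\equiv0,\qquad I(w^0)\,\theta\equiv\chi^a\pmod{\chi^N}.
\]
Substitute
\[
w=w^0+(\chi^Nv_1,\ \chi^Nv_2,\ \chi^{N-a}\theta v_3)
\]
into $\Psi$ and divide by $\chi^N$. Modulo $\chi$, the result is $v_3$ plus terms which do not involve $v_3$. Near $\{\chi=0\}$ it therefore defines a smooth scheme, whose part over $\{\chi\neq0\}$ is an open subset of $U$. Glue this scheme to $\cS|_{\chi\neq0}$. We obtain a smooth stack $\cW$ over the projective closure of $\fB\times_{\bA^1}\cZ$. Let $p:\cV\to\cZ$ be its space of sections with value $x_\infty$ at $\infty$.

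The choices of $w^0$ and $\theta$ form an iterated affine bundle $\cY^+$ over our \'etale chart of $\cY$, and $\cY^+$ maps to $\cV$. At its points over $\cY_0$, the tangent sheaf of $\cW$ modulo torsion contains $s^*T_S$ twisted down by a divisor of degree $\leq Cm$. This follows from Lemma \ref{lemm:base}(2) and the substitution. Since $\mu(s)\geq\delta(\widetilde\alpha)/7$, the obstruction group vanishes, and $p$ is smooth at these points.

\textbf{Step 2: locality.} Consider two sections over the same point of $\cZ$ with $\varepsilon\neq0$, one of which comes from $M$. Along $\{\chi=0\}$, the generators of the unit group of $U$ have orders bounded by that of $\chi^{a'}$, where $a'$ is absolute and independent of $N$. Their values on the two sections have ratio $1$ modulo $\chi^{N-a'}$. For $N$ large, the two sections thus have the same orders of contact with the lines there, the same $Z^J$ and the same jets along $D_0$. Consequently the second section, given the same base classes along $\{\chi=0\}$, also lies in $M$. Membership in the image of $\sigma_b$ is preserved as well.

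So the part of $\cY^+$ over $M\times\bG_m$ is the preimage of a locally closed subset of $\cZ$. A section of $\cW$ determines all the coordinates, and $p$ is open. Hence $\cY^+$ is the reduced preimage of the closure of that subset. By smooth base change, $\cF$ is pulled back from $\cZ$. The map $\sigma$ does not change the local data, so $\cF'$ is pulled back from the same complex.

\textbf{Step 3: the strata.} Stratify $\cY_0$ by the number of special points, and by the base classes and orders of vanishing at them. These strata are conical. By (N3) we may assume that the special points lie near $0$.

Up to the affine bundle $\cY^+$, the map to $\cZ$ factors through the positions of the special points, the values $\lambda^\flat$, and a jet $\xi$ of the handle of total length $\leq Cm$. The map to these data is smooth by the bound on $\mu(s)$. Its fibers are spaces $Q_{\alpha'}(\xi)$ with $\delta(\alpha')\geq\delta(\alpha)-Cm$. Strata of large codimension are negligible, and the costalks of $\cF$ lie in non-negative degrees. Corollary \ref{coro:jets}, \eqref{eq:strata} and (N2) now give the first claim.

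Finally, the vanishing of $H^1$ in Step 1 persists for nearby sections, and it implies that $M$ is unobstructed there. The cone over the obstructed locus of $M$ therefore meets $\cY_0$ only inside the discarded set. This bounds its dimension and proves the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{theo:sections}}

\begin{proof}
As $\infty$ and $x_\infty$ vary, the loci $M$ cover $M_\alpha(\fc)$. So Lemma \ref{lemm:special} gives (1), and Proposition \ref{prop:degenerate} gives the first half of (2).

We prove the vanishing in (2) by induction on $i$, under the hypothesis
\[
\delta(\alpha)\geq C_3n+C_4i+O(1),
\]
where $C_4$ is much larger than $C_3$. Fix the pair $(b,\ell_b)$, and write $H_b^*$ for cohomology relative to the image of $\sigma_b$.

Let $\widetilde B$ be the component through $(b,\ell_b)$ of the curve of pairs $(b',\ell')$ over $B^\circ$. Remove from it all other points lying over $\fc$. Let $\cU\subset M_{\alpha-\ell}(\fc)\times\widetilde B$ be the open set where $b'$ is sent into $\cC_{\ell'}$. It contains the whole fiber over $(b,\ell_b)$.

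The complement of $\cU$ is stratified by the non-zero base class $\gamma$ at $b'$ and by the jet of the handle of length $|\gamma|+1$. By (1) and the first half of (2), each stratum is either negligible or of codimension $\geq|\gamma|$. Its fibers are spaces $M_{\alpha-\ell-\gamma}(\fc')$, where $\fc'$ has size $n+|\gamma|+1$. By induction, their groups $H_b^*$ vanish in degrees $\leq i-|\gamma|$. By purity and \eqref{eq:strata}, the complement contributes only in degrees $\geq i+2$. Hence
\[
H_b^i(\cU)=H_b^i(M_{\alpha-\ell}(\fc)\times\widetilde B)=H_b^i(M_{\alpha-\ell}(\fc)).
\]

Let $\omega\in H_b^i(M_\alpha(\fc))$. Adding $\ell'$ at $b'$ gives a map $\cU\to M_\alpha(\fc)$. The pullback of $\omega$ vanishes on the fiber over $(b,\ell_b)$, so by the last display it vanishes on all of $\cU$.

Now choose $(\infty,\ell)\in\widetilde B$ with $\infty\neq b$. The map $\sigma$ in Proposition \ref{prop:degenerate} factors through $\cU$, and by that proposition it is injective in degree $i$. Thus $\omega|_M=0$ for every $x_\infty$. The same purity argument, applied at the fixed point $\infty$, shows that restriction to $M$ is injective in degree $i$ for general $x_\infty$. Hence $\omega=0$.

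For (3) we use Katz's bound: a subscheme of $\bA^N$ defined by $r$ equations of degree $\leq d$ has total compactly supported Betti number at most $3(2+d)^{N+r}$ (\cite[Theorem 12]{Kat01}).

Pass to the Galois cover of $B$ which splits the lines. Its degree is absolutely bounded. Up to a torsor under a torus of bounded rank, a quasi-section is given by line bundles with sections $x_L$, subject to the Cox relations and to Galois descent. The torsor changes Betti sums by at most a polynomial in the dimension, by the Gysin sequence.

The requirement to land in $\cS$ says that certain monomials $y_a$ in the $x_L$ have no common zero over $B^\circ$. Fix their bounded common order at each bad point, and divide by it. The requirement then becomes the solvability of $\sum v_ay_a=e$ for each of two generators $e$ of a line bundle of large degree. The solutions $(v_a)$ form an affine bundle. In all, we have an absolutely bounded number of sections and identities, and the sections have total degree $\leq C|\alpha|+O(1)$.

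Choose a function $t$ of degree $2g+1$ on $B$. Up to twists by $t^*\cO(1)$, the line bundles and their structural isomorphisms vary in a fixed variety. Divide it into finitely many affine pieces on which all the pushforwards to $\bP^1$ split. A section is then a vector of polynomials in $t$. Products and Galois conjugates are given by finitely many structure constants, which we use as coordinates on the piece. With $O(1)$ further variables, the piece itself is defined by quadrics.

The identities now become $C|\alpha|+O(1)$ equations of absolutely bounded degree in $C|\alpha|+O(1)$ variables. The condition $\fc$ is a Boolean combination of $Cn+O(1)$ further such equations, obtained by reducing modulo a polynomial in $t$. We treat the negations, and the conditions $x_L\not\equiv0$, by excision. Katz's bound gives (3).
\end{proof}

\section{Manin's Conjecture}

We return to the setting of the introduction, and may assume that $U(K)\neq\emptyset$. Implied constants may depend on $q$, $X$ and $\mathbf h$. Put
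\[
F(\alpha)=q^{-|\alpha|}\,\#\{P\in U(K)\mid\mathbf h(P)=\alpha\}.
\]
A geometric class is regarded as an element of $\Pic(X)^\vee$ by intersection. Theorem \ref{theo:sections}(1) and (3), together with the trace formula, give
\begin{equation}\label{eq:crude}
N(d)\ll C^dq^d.
\end{equation}

\subsection{Changing the class}

Let $e$ be the degree over $\bF_q$ of the constant field of the splitting field of $X$.

\begin{prop}\label{prop:step}
For each $\theta>0$ there is $\eta=\eta(\theta,g)>0$ such that the following holds once $q$ is large in terms of $\theta$ and $g$. Let $X\to X'$ contract a Galois-stable, possibly empty, set of disjoint lines, each with $\alpha\cdot L\leq\eta|\alpha|$. Suppose that the image of $\alpha$ on $X'$ has $\delta\geq\theta|\alpha|$. Then for any geometric system of lines $\ell$ on $X'$, or any ruling if $X'$ is a quadric,
\[
F(\alpha+e\ell)-F(\alpha)\ll q^{-\eta|\alpha|}.
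\]
\end{prop}

\begin{proof}
Put $d=|\alpha|$. We choose $\eta_1$ small in terms of $\theta$ and $g$, and then $\eta$ small in terms of $\eta_1$. We apply Section \ref{sec:sections} to $X'$, making all choices compatibly with Frobenius. In degree $\geq6$ a toric boundary over $K$ exists, since $X'(K)\neq\emptyset$.

Partition the points of height $\alpha$ by their divisor of contact with the blown-up points. Partition further by their residue class $\xi$ on $X'$ modulo twice the image of this divisor plus a fixed divisor at the bad places. There are $O(q^{C\eta d})$ parts, and the list of parts is unchanged when $\ell$ is added to $\alpha$.

In each part we count the quasi-sections of $X'$ with residue $\xi$ and a fixed height $\alpha'$ which are \emph{clean} at all other places. Clean means that there is no base point and that the blown-up points are avoided. We have $|\alpha'|\leq d+C\eta d+O(1)$.

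The complements of the lines in $X$ and in $X'$ differ by finitely many curves of degree $\geq2$ on $X'$. We may ignore quasi-sections whose handles lie on these curves. Indeed, a curve of degree $\geq3$ has $O(q^{2m/3})$ points of height $m$. A handle in a conic forces the total base degree to be at least $\theta d-O(1)$. By Lemma \ref{lemm:base}(1), a given handle admits at most $C^dq^{m/2+O(1)}$ choices of base classes of total degree $m$. So these quasi-sections contribute $O(C^dq^{|\alpha'|-\theta d/3})$.

By Chebotarev's theorem there is a totally split place $v$ of any large degree $n_1$ divisible by $e$. Take $n_1=\eta_1d+O(1)$. We replace cleanness at $v$ by the condition of lying in $\cC_\ell$. We express cleanness at the other places by M\"obius inversion, truncated to divisors of degree $\leq n_1$.

The error is supported on quasi-sections which are unclean at places of total degree $\geq n_1$, and each of these has weight at most $C^d$. Every unclean place lowers the height of the handle on $X$ by at least its degree. By \eqref{eq:crude} and the count of base classes above, the error is $O(C^dq^{|\alpha'|-n_1/2})$.

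What remains is a signed sum of $O(q^{Cn_1})$ numbers $\#M_{\alpha'}(\fc)(\bF_q)$, where $\fc$ has size $\leq Cn_1+O(1)$. Adding $\ell$ at $v$ is a morphism
\[
M_{\alpha'}(\fc)\to M_{\alpha'+n_1\ell}(\fc)
\]
defined over $\bF_q$. Geometrically it is a composite of $n_1$ maps $\sigma_b$. By Theorem \ref{theo:sections}(2), its relative cohomology vanishes in degrees $\leq i=\theta d/C$. This holds with coefficients in $\bF_2$, and hence in $\bQ_2$.

By Poincar\'e duality on the smooth loci, the top $i$ compactly supported cohomology groups agree up to a Tate twist. Deligne's bound on weights and Theorem \ref{theo:sections}(3) control the other groups. Therefore
\[
q^{-n_1|\ell|}\,\#M_{\alpha'+n_1\ell}(\fc)(\bF_q)-\#M_{\alpha'}(\fc)(\bF_q)\ll C^dq^{|\alpha'|-i/2}.
\]
Collecting the errors, we find
\[
F(\alpha+n_1\ell)-F(\alpha)\ll C^dq^{C\eta d}\bigl(q^{-\eta_1d/2}+q^{C\eta_1d-\theta d/C}\bigr)\ll q^{-\eta d}
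\]
for large $q$. Apply this to $\alpha$ with $n_1+e$ and to $\alpha+e\ell$ with $n_1$, and subtract.
\end{proof}

\begin{lemm}\label{lemm:conic}
There is $\theta_0=\theta_0(g)>0$ with the following property. Suppose that $|\alpha|$ is large, $\delta(\alpha)\geq-\delta_0$, and $\alpha\cdot R\leq\theta_0|\alpha|$ for a geometric conic class $R$. Then $R$ is Galois invariant, and
\[
F(\alpha+R)-F(\alpha)\ll q^{-|\alpha|/4}.
\]
\end{lemm}

\begin{proof}
The sum of two distinct conic classes is big. So $R$ is unique, and it defines a map $X\to\bP^1_K$. The points of height $\alpha$ or $\alpha+R$ lie in $O(q^{2m})$ smooth fibers, where $m=\alpha\cdot R+O(1)$.

Each such fiber is a conic defined by equations of height $\leq Cm$. An isotropic quadratic form over $K$ has a zero whose height is bounded linearly in that of the form (\cite{Pfi97}). Projection from this zero parametrizes the fiber by forms of height $\leq Cm$.

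By taking resultants, the image of $y\in\bP^1(K)$ has height $h_{\cO(1)}(y)R$ plus a term of size $\leq Cm$. This term depends only on $y$ modulo a divisor of degree $\leq Cm$. By Riemann--Roch and M\"obius inversion, a given residue class contains $c'q^{2a}+O(q^{a+Cm})$ points of height $a$, where $c'$ does not depend on $a$. Here $2a=|\alpha|+O(m)$. The main terms cancel in the difference, which is therefore $O(q^{-|\alpha|/2+Cm})$.
\end{proof}

\subsection{The counting function}

\begin{proof}[Proof of Theorem \ref{theo:main3}]
Choose $\theta_1$ small in terms of $\theta_0$, and put
\[
\theta_{j+1}=\tfrac12\min\bigl(\theta_j,\ \eta(\theta_j/2,g)\bigr),\qquad\theta_*=\theta_{29}.
\]

The systems of lines span the geometric Picard group over $\bQ$. So the classes $e\ell$ generate a subgroup containing $e'\Pic(X)^\vee$, for some multiple $e'$ of $e$. Suppose first that $\delta(\alpha)\geq\theta_*|\alpha|/2$. Proposition \ref{prop:step} with $X'=X$ shows that translation by any fixed element of $e'\Pic(X)^\vee$ changes $F(\alpha)$ by $O(q^{-\eta|\alpha|})$. Summing in the anticanonical direction gives
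\begin{equation}\label{eq:deep}
F(\alpha)=c(\alpha)+O(q^{-\eta|\alpha|}),
\end{equation}
where $c$ is periodic modulo $e'$.

Now let $\alpha$ be any class of large degree with $\delta(\alpha)\geq-\delta_0$. We find a geometric nef class $\beta$ of degree $2$ or $3$ which is orthogonal to every line with $\alpha\cdot L<\theta_*|\alpha|$, and which satisfies
\[
F(\alpha)-F(\alpha-e'\beta)\ll q^{-\eta|\alpha|}.
\]

\textbf{Case 1:} $\alpha\cdot R\leq\theta_0|\alpha|/2$ for a conic class $R$. Take $\beta=R$ and apply Lemma \ref{lemm:conic}. If $L\cdot R>0$, then $L+2R$ is big, so $\alpha\cdot L\geq|\alpha|/C$.

\textbf{Case 2:} there is no such $R$. There are at most $27$ lines, so for some $j\leq28$ no ratio $\alpha\cdot L/|\alpha|$ lies in $[\theta_{j+1},\theta_j)$. The lines with ratio below $\theta_{j+1}$ form a Galois-stable set. They are disjoint, since two lines which meet add up to a conic class. Contract them, and take for $\beta$ a class $\ell$ as in Proposition \ref{prop:step}.

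Subtract such classes as long as $\delta<\theta_*|\alpha|/2$. This does not change $\delta$. We stop either at a class to which \eqref{eq:deep} applies, or in a fixed finite set. The final degree is at least $\delta(\alpha)$, and the errors form a geometric series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main2}]
Sum Theorem \ref{theo:main3} over the classes of degree $d$. Each coset of $e'\Pic(X)^\vee$ contains a periodic multiple of $d^{\rho-1}$ of these classes, up to $O(d^{\rho-2})$. The sum of $q^{-\eta\delta(\alpha)}$ over them is also $O(d^{\rho-2})$.
\end{proof}

\subsection{Peyre's constant}

\begin{proof}[Proof of Theorem \ref{theo:main1}]
By the previous proof, the mean of $c_d$ is $\alpha(X)$ times the mean of $c$. Let $O$ run over the closed points of $\bP^2_K$ which are blown up, with residue fields $K_O$. We choose $\mathbf h=(a,(m_O))$, where $a$ is the standard height on $\bP^2$, and $m_O=\sum_vh_{O,v}$ is a height for the exceptional divisor over $O$. We normalize the local heights so that the given local anticanonical heights correspond to $3a-\sum m_O$. Then
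\[
\omega_v=q^{\sum_Oh_{O,v}}\,\omega_{\bP^2,v}.
\]

Fix $m=(m_O)$ and let $a\to\infty$. By Riemann--Roch, the points of $\bP^2(K)$ of height $a$, each with mass $q^{-3a}$, equidistribute for the Tamagawa measure $\tau_{\bP^2}$. Those which meet a blown-up point at a given place $v$ with $\deg v\leq a/3$ have total mass $O(q_v^{-2})$. By \eqref{eq:crude}, those which do so at a larger place have mass $o(1)$. Hence
\[
\lim_{a\to\infty}F(a,m)=q^{\sum m_O}\,\tau_{\bP^2}\Bigl\{\textstyle\sum_vh_{O,v}=m_O\text{ for all }O\Bigr\}=:G(m).
\]
By Theorem \ref{theo:main3}, $c$ depends only on $m$. The difference $G(m)-c(m)$ is bounded, and it tends to $0$ as all the $m_O$ tend to infinity.

Let $Z_K$ and $Z_{K_O}$ be the zeta functions in the variable $q^{-s}$, and put $r_K=\lim_{t\to1/q}(1-qt)Z_K(t)$. Then
\[
\sum_mG(m)\prod_Ot_O^{m_O}=q^{2-2g}\,r_K\prod_v(1-q_v^{-1})\int\prod_O(qt_O)^{h_{O,v}}\,\omega_{\bP^2,v}.
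\]
For $|t_O|\leq1$, the factor at a good place is
\[
1+\sum_Os_{O,v}\,t_O^{\deg v}q_v^{-1}+O(q_v^{-2}),
\]
where $s_{O,v}$ is the number of places of $K_O$ of relative degree one over $v$. So the product is $\prod_OZ_{K_O}(t_O/q)$ times a uniformly convergent product.

Multiply by $\prod(1-t_O)$ and let each $t_O$ tend to $1$. The left side tends to the mean of $c$. Since $L(t,\Pic\,X_{\overline K})=Z_K(t)\prod_OZ_{K_O}(t)$, the right side tends to $\tau(X)$.

Finally, suppose that every $K_O$ has constant field $\bF_q$. Then the only pole of $Z_{K_O}(t/q)$ on the unit circle is $t=1$. The same limit, taken at the other roots of unity, shows that all the other Fourier coefficients of $c$ vanish. Thus $c=\tau(X)$. Since $-K_X$ is primitive, $c_d=\alpha(X)\tau(X)$ for every $d$.
\end{proof}

\end{document}
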